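# How Wide Is Wide Enough: Counting Logic Identifies Graphs with an Excluded Minor Using Polynomially Many Variables

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how many variables first-order logic with counting quantifiers needs to describe a graph up to isomorphism. Grohe (2012) proved that, for every $h$, some number $k$ of variables suffices for all $K_h$-minor-free graphs. His proof builds on a definable version of graph minor theory and yields enormous values of $k$. We prove that $k$ can be taken polynomial in $h$. Equivalently, $K_h$-minor-free graphs have polynomial Weisfeiler–Leman dimension, and they are determined by their homomorphism counts from graphs of treewidth $h^{O(1)}$. The main step is a graph theoretic analysis of colour refinement: after polynomially many vertices are individualised, the vertices that remain ambiguous contain no large well-linked set close to a prescribed one. The proof uses the graph minor structure theorem, but never has to define a surface or a vortex in the logic.

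## 1 Introduction

The $k$-variable fragment $\mathsf C^k$ of first-order logic with counting quantifiers has the distinguishing power of the $(k-1)$-dimensional Weisfeiler–Leman algorithm [2]. By a theorem of Dvořák [3], two graphs are $\mathsf C^k$-equivalent exactly when they are homomorphism indistinguishable over the class $\mathcal{TW}_{k-1}$ of graphs of treewidth less than $k$. Fluck, Seppelt, and Spitzer [4] studied this correspondence for width and depth simultaneously. They obtained lower bounds by turning strategies for Robber in a graph searching game into strategies for Duplicator.

This paper concerns the opposite question: how much width is enough? A graph $G$ is *identified* by $\mathsf C^k$ if every graph that is $\mathsf C^k$-equivalent to $G$ is isomorphic to it. No fixed $k$ works for all graphs [2]. The number of variables needed is at most linear in the treewidth [11] and in the Euler genus [10]. Four variables suffice for planar graphs [16], and a recent preprint lowers this to three [5].

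The deepest result of this kind is due to Grohe [7, 8]: for every $h$, some $\mathsf C^k$ identifies all graphs without a $K_h$-minor. Its proof fills a monograph and gives no useful bound on $k$. Grohe and Kiefer [10] asked for such a bound and remarked that an exponential one would already be major progress. The isomorphism test of Grohe, Neuen, and Wiebking [12] for these graphs relies on group theory and does not bound $k$. Our main result is a polynomial bound.

**Theorem 1.** *There is a polynomial $k(h)$ such that $\mathsf C^{k(h)}$ identifies every vertex-coloured $K_h$-minor-free graph $G$. Moreover, two vertices of $G$ that satisfy the same $\mathsf C^{k(h)}$-formulae lie in the same orbit of its automorphism group.*

Thus a graph that needs $k$ variables has a clique minor of order $k^{\Omega(1)}$. This is optimal up to the degree of the polynomial. In terms of homomorphism counts, the result reads as follows.

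**Corollary 2.** *Let $w(h)$ be the least $w$ such that every $K_h$-minor-free graph is determined, among all graphs, by its homomorphism counts from $\mathcal{TW}_w$. Then $\Omega(h^2)\le w(h)\le h^{O(1)}$.*

Towards Theorem 1, we analyse colour refinement. Let $\operatorname{fix}(X)$ be the set of vertices that receive a unique colour once the vertices of $X$ are individualised. Pebbles on $X$ pin down all of $\operatorname{fix}(X)$, so these vertices act as free cops in a searching game. The next theorem says that few pebbles leave Robber no room near a given well-linked set.

**Theorem 3.** *There are polynomials $r=r(h)$ and $\sigma=\sigma(h)$ with the following property. Let $G$ be $K_h$-minor-free and let $S$ be well-linked in $G$ with $|S|\ge\sigma$. Then there is a set $X\supseteq S$ with $|X\setminus S|\le r$ such that no $r$-element set that is well-linked in $G-\operatorname{fix}(X)$ is joined to $S$ by $r$ disjoint paths in $G$.*

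The only deep ingredient is the local structure theorem of Robertson and Seymour [19], with the polynomial bounds of Gorsky, Seweryn, and Wiederrecht [6]. The difficulty is that colour classes need not respect the embedding that this theorem provides. A vertex in a flat part of the surface may have the same colour as a vertex in a vortex.

We overcome this in two steps. First, a path of ambiguous colours can be followed in two disjoint ways. This creates copies of $K_{3,p}$, which force many such paths to run all the way to a vortex. Disjoint lifts of this kind were used for large colour classes in [12]. Second, these paths cut the surface into strips, and we delete one of them colour by colour. Minimum cuts can be chosen as unions of colour classes, an idea familiar from [1, 9]. When the connectivity across the strip first drops, planarity therefore exposes a vertex of unique colour on the path, which is a contradiction.

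Theorem 1 follows by two nested inductions in the style of the classical arguments for treewidth [11, 18].

## 2 Preliminaries

**Graphs and Linkages.** Graphs are finite and simple, and may carry vertex colours. We identify paths with their vertex sets when convenient. We write $N(C)$ for the set of neighbours of $C$ outside $C$. A set $S$ is *well-linked* if any two subsets of $S$ of the same size $m$ are joined by $m$ disjoint paths.

**Observation 4.** *If $S$ is well-linked and each of $U_1,U_2$ is joined to $S$ by $m$ disjoint paths, then there are at least $m/2$ disjoint $U_1$–$U_2$ paths.*

Indeed, a set of fewer than $m/2$ vertices misses more than $m/2$ paths of each family, and it cannot separate their ends in $S$. Now apply Menger's theorem.

**Colour Refinement.** For $X\subseteq V(G)$, give each vertex of $X$ a new colour of its own. Then repeatedly refine the colour of every vertex by the multiset of colours of its neighbours. We call the stable colouring $\chi_X$ and its colour classes simply *classes*. A vertex is *fixed* if its class is a singleton, and $\operatorname{fix}(X)$ is the set of fixed vertices. A union of classes is *saturated*.

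In the *quotient graph* $Q$, two classes are adjacent if an edge of $G$ joins them. The edges between adjacent classes form a biregular graph. Hence every walk $E_0,\dots,E_p$ in $Q$ has a *lift* $v_0,\dots,v_p$ in $G$, with $v_i\in E_i$, through any one prescribed vertex. In particular, in a subgraph induced by a saturated set, the vertices reachable from a saturated set form a saturated set.

Given disjoint, non-adjacent sets of *sources* and *sinks*, a *cut* is a set of other vertices that meets every source–sink path. The following lemma is proved in Appendix A.1.

**Lemma 5.**

1. *If a connected set of classes contains a singleton class, then its union is connected.*
2. *Every path in $Q$ without singleton classes has two disjoint lifts.*
3. *Consider a subgraph induced by a saturated set, with saturated sets of sources and sinks. Some minimum cut is saturated, and every class that meets a minimum cut is contained in a minimum cut.*

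**Logic of Graphs.** Let $G,H$ be graphs and let $X\subseteq V(G)$ with $|X|\le k$. A map $\pi\colon X\to V(H)$ is a *position* if an enumeration of $X$ and its image satisfy the same $\mathsf C^k$-formulae. Restrictions of positions are positions. Given $\pi$, we run colour refinement on both graphs, with the same initial colour on $x$ and $\pi(x)$, and write $\chi_X$ for the result on both.

**Fact 6** ([13, 14]). *Let $\pi$ be a position with domain $X$, where $|X|\le k-2$. There is a bijection $f\colon V(G)\to V(H)$ extending $\pi$ such that $\pi\cup\{v\mapsto f(v)\}$ is a position for every $v$. This bijection preserves $\chi_X$.*

**Surfaces and Vortices.** We use the language of [6, 15].

**Definition 7.** A *rendition* of a graph in a closed surface $\Sigma$ consists of closed discs in $\Sigma$ called *cells*, a subgraph $G_c$ for each cell $c$, and a set of vertices called *nodes*, which are identified with distinct points of $\Sigma$. We require that:

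- cells meet only in nodes, and contain nodes only on their boundaries;
- the graph is the edge-disjoint union of the graphs $G_c$;
- the nodes in $G_c$ are those on the boundary of $c$, and every vertex in two of the graphs $G_c$ is a node.

A cell is *small* if it has at most three nodes, and a *vortex* otherwise. A vortex $c$ has *depth* at most $a$ if every set of cyclically consecutive nodes of $c$ can be separated in $G_c$ from the other nodes by at most $a$ vertices.

The vertices of $G_c$ for a vortex $c$, including its nodes, are *vortex vertices*. We write $G_0$ for the graph that remains when all vortex vertices are deleted.

**Theorem 8** (Polynomial local structure theorem [6]). *There are polynomials $a=a(h)\ge1$ and $\sigma_0(h,M)$ with the following property. Let $G$ be $K_h$-minor-free and let $S$ be well-linked with $|S|\ge\sigma_0(h,M)$. Then there is a set $A$ of at most $a$ vertices such that $G-A$ has a rendition in a surface of Euler genus at most $a$, with at most $a$ vortices, each of depth at most $a$. Moreover, some component of $G_0$ contains $M$ nodes that are joined to $S$ by $M$ disjoint paths in $G$.*

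The last assertion is usually phrased as follows: the rendition contains a flat wall of prescribed size whose tangle is a truncation of the tangle of $S$. To obtain our form, take one node from each of $M$ rows in the interior of that wall and apply Menger's theorem.

The vertices of a small cell $c$ other than its nodes are *hidden* in $c$. A set is hidden in $c$ if all its vertices are. A connected subset of $G-A$ that meets $G_c$ is either hidden in $c$ or contains a node of $c$.

Let $\widehat G$ be the multigraph embedded in $\Sigma$ that has, in each small cell, a complete graph on the nodes and one new vertex, the *centre*. If there are three nodes, the centre is drawn inside their triangle.

**Observation 9.** *If a graph has a minor model in $G_0$ in which no cell hides two branch sets, then it is a minor of $\widehat G$.*

To see this, replace each hidden branch set by the centre of its cell, and every other branch set by its set of nodes.

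## 3 Colour Refinement on Graphs with an Excluded Minor

In this section, we prove Theorem 3. With $a=a(h)$ as in Theorem 8, put
$$b=12a^2(2a+8),\quad z=9b,\quad q=2z+8,\quad n=12a^2q,\quad M=1000a^2n,$$
and let $r=M+a$ and $\sigma=\sigma_0(h,M)$. Fix $G$ and $S$ as in Theorem 3, and fix the set $A$ and the rendition given by Theorem 8.

### 3.1 Strips between a Connected Set and a Vortex

Let $F\subseteq V(G_0)$ be connected and contain a node. A *spoke* is a path from $F$ to a vortex vertex whose interior lies in $G_0-F$. Among many spokes, many run in parallel. The next lemma collects the consequences that we need. Its proof is in Appendix A.2.

**Lemma 10.** *Let $m\ge3$. Consider $12a^2m$ spokes with disjoint interiors, such that no cell contains the first edges of more than three of them. Then there are $P_1,\dots,P_m$ among them with the following properties. Here $t_i$ is the second vertex of $P_i$, and $I$ is the union of the components of $G_0-F-P_1-P_m$ that meet $P_2,\dots,P_{m-1}$.*

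- **(S1)** *For $i<j$ there is a set $B_{i,j}$ of at most $a+2$ vortex vertices, including the last vertices of $P_i$ and $P_j$, such that $F\cup P_i\cup P_j\cup B_{i,j}$ separates in $G-A$ the $P_l$ with $i<l<j$ from the $P_l$ with $l<i$ or $l>j$.*
- **(S2)** *Let $1<i<l<j<m$, and let $K\subseteq I$ be connected and contain $t_i$ and $t_j$. Then every path in $G-A$ from $t_l$ to a vortex vertex meets $F\cup K$.*
- **(S3)** *In every $K_{3,3}$-model with one branch set equal to $F$ and the others contained in $I$, some cell hides two branch sets.*

**Corollary 11.** *Let $F,K\subseteq V(G_0)$ be disjoint and connected, and let $F$ contain a node. In any family of internally disjoint $F$–$K$ paths in $G-A$, fewer than $b$ contain a vortex vertex.*

*Proof.* Otherwise, truncate $b$ of the paths at their first vortex vertex. These spokes are disjoint outside $F$, so at most three start in any cell. Apply Lemma 10 with $m=2a+8$, and consider (S1) for $(i,j)=(1,a+5)$. There are $a+3$ spokes on either side. Hence on either side one of the original paths avoids $B_{i,j}$. These two paths are joined through $K$, contrary to (S1). ∎

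### 3.2 Finding the Frontier of an Ambiguous Region

Run a breadth-first search, starting at a node, in the component of $G_0$ given by Theorem 8. Let $N_0$ be the set of discovered vertices, $v_0$ the vertex being processed, and $F_0$ the set of vertices processed so far, including $v_0$. Each discovery raises the maximum number of disjoint $N_0$–$S$ paths in $G$ by at most one. Stop when this number is $M$.

Then $F_0$ is connected, $F_0\subseteq N_0\subseteq F_0\cup N(F_0)$, and all $G_0$-neighbours of $F_0\setminus\{v_0\}$ lie in $N_0$. Let $Y_0$ be a set of $M$ vertices separating $N_0$ from $S$, and put
$$X=S\cup A\cup Y_0 .$$
From now on, classes are those of $\chi_X$.

Suppose that Theorem 3 fails for this $X$, as witnessed by an $r$-element set $U$. It lies in one component of $G-\operatorname{fix}(X)$. Let $Z$ be the union of the classes that meet this component. These classes are not singletons, they form a connected set in $Q$, and $N(Z)\subseteq\operatorname{fix}(X)$.

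Since $r>M$, some $U$–$S$ path avoids $Y_0$. By lifting, every vertex of $Z$ is joined to $S$ in $G-Y_0$. Therefore $Z\cap N_0=\emptyset$.

**Lemma 12.** *There are sets $F,W\subseteq V(G_0)$ and a set of $20an$ vertices of $W\setminus F$, called exits, such that:*

- **(F1)** *$F$ is connected, contains a node, and avoids $Z$. All vertices of $W$ are fixed, and no path in $G_0-W$ joins $Z$ to $F$.*
- **(F2)** *Every exit has neighbours in $F$ and in $Z$, and no cell hides two exits.*
- **(F3)** *Any two disjoint sets of $m$ exits are joined by at least $m/2$ disjoint paths in $G-A-F$ whose interiors avoid $W$.*

*Proof.* Let $F$ be the component of $G_0-Z-(N(Z)\setminus F_0)$ containing $F_0$, and put
$$W=(N(F)\cup\{v_0\})\cap N(Z)\cap V(G_0).$$
No vertex of $F\setminus\{v_0\}$ has a $G_0$-neighbour in $Z$. So every edge of $G_0$ that leaves $F$ has an end in $W$. This gives (F1).

By Observation 4, there are at least $M/2-a-1$ disjoint $N_0$–$U$ paths avoiding $A\cup\{v_0\}$. Let $\Omega$ consist of $F\cup W$ and the vortex vertices adjacent to $F$. Then $N_0\subseteq\Omega$. Call the last vertex in $\Omega$ on each path a *candidate*, and the rest of the path from there its *tail*.

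A candidate does not lie in $F$, since its successor would then lie in $\Omega$. So it is adjacent to $F$, and it is a vortex vertex or belongs to $W$. Property (F3) holds for all candidates: apply Observation 4 in the union of $G[Z]$ and the relevant tails, where $U$ is well-linked.

Fewer than $n$ candidates are vortex vertices. Otherwise, apply Lemma 10 with $m=4a+14$ to spokes consisting of single edges. By (S1), at most $a+2$ vertices separate two sets of $2a+6$ candidates in $G-A-F$. This contradicts (F3).

Next, a small cell $c$ hides at most $3(a+3)$ candidates. Suppose it hides more, and let $Y_c$ consist of $A$ and the nodes of $c$. At most $a+3$ tails meet $Y_c$, and so do at most $a+3$ of the $r$ disjoint $U$–$S$ paths. Hence more than $a+3$ vertices of $S$ are hidden in $c$. On the other hand, more than $a+3$ of the $M$ paths in Theorem 8 avoid $Y_c$, and these end in vertices of $S$ outside $G_c$. This contradicts the well-linkedness of $S$.

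Discard the vortex candidates, and keep at most one hidden candidate per cell. At least $(M/2-a-1-n)/(3a+9)\ge20an$ candidates remain. ∎

### 3.3 Reaching a Vortex

Let $\mathcal N$ be the set of classes in $Z$ that contain no vortex vertex. An *arm* is a set
$$T=\{t\}\cup E_1\cup\dots\cup E_m\qquad(m\ge0),$$
where $t$ is an exit, $\{t\},E_1,\dots,E_m$ is a path in $Q$, all $E_i$ lie in $\mathcal N$, and the last class of this path has a neighbour that is a vortex vertex. Arms are saturated and connected, and they lie in $G_0-F$.

**Lemma 13.** *There are $n$ disjoint arms.*

*Proof.* We first show that a component of $Q[\mathcal N]$ is adjacent to at most $14a+4$ exits. Take a rooted spanning tree of the component and attach the adjacent exits as leaves. Repeatedly cut off the subtree below a deepest vertex that has at least five exits below it. At most four exits are left over.

Consider a subtree that was cut off, with $\ell\ge5$ exits. The *legs* of a path $J$ of non-exits are those components of the subtree minus $J$ that contain an exit. The root alone has at least $\ell/4$ legs.

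Some path also has at least five legs. To find it, pass to the minimal subtree containing the exits. If at most two of its vertices have degree at least three, take the minimal path containing them. Otherwise, take a minimal path containing three such vertices. So we can choose $J$ with $p\ge\max(5,\ell/4)$ legs.

By Lemma 5, $J$ has disjoint lifts $J',J''$, and the union of each leg is connected. Each leg is adjacent to $J'$, to $J''$, and through its exit to $F$. This is a $K_{3,p}$-model in $G_0$. The models for different subtrees share only $F$.

By (F2), no cell hides two legs. Neither $J'$ nor $J''$ is hidden, because five legs would then meet the cell and two of them would be hidden in it. By Observation 9, the union of these graphs $K_{3,p}$, glued at one vertex, embeds in $\Sigma$. Euler genus is additive over blocks [17], and by Euler's formula the Euler genus of $K_{3,p}$ is at least $(p-2)/2\ge\ell/14$. Hence the numbers $\ell$ sum to at most $14a$, as required.

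Now consider the subgraph of $Q$ on $\mathcal N$ and the exits. Call one of its vertices a *target* if it is adjacent to a class of $Z$ outside $\mathcal N$. Disjoint exit–target paths yield disjoint arms. If there are no $n$ such paths, then a set $\mathcal Y$ of fewer than $n$ vertices meets all exit–target paths.

An exit outside $\mathcal Y$ is not a target, so it is adjacent to a component of $Q[\mathcal N]$. Either this component comprises all classes of $Z$, or it contains a target and thus meets $\mathcal Y$. So at most $n$ components occur. The number of exits is then at most $n+n(14a+4)<20an$, a contradiction. ∎

### 3.4 Crossing a Strip

Each arm yields a spoke. Take an edge from $F$ to its exit, followed by a lift of its path that ends at a neighbour of a vortex vertex, followed by that vortex vertex. By (F2), at most three of these spokes start in any cell, since such a cell has a node in $F$.

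Apply Lemma 10 with $m=q$. We obtain spokes $P_1,\dots,P_q$, with arms $T_1,\dots,T_q$ and exits $t_1,\dots,t_q$. Put
$$G'=G-A-W-T_1-T_q .$$
The vertex set of $G'$ is saturated.

**Claim 14.** *There are consecutive indices $1<\lambda<\mu<\rho<q$ such that $G'$ contains $2b$ disjoint paths from $T_\lambda$ to $T_\rho$, and each of $T_\lambda,T_\rho$ contains a node.*

*Proof.* Let $p=z+5$. By (F3), at least $z/2$ disjoint paths lead from $\{t_5,\dots,t_{p-1}\}$ to $\{t_{p+3},\dots,t_{q-1}\}$. At least $4b$ of them avoid $B_{2,p+2}\cup B_{1,4}\cup B_{p,q}$. By (S1), each of these meets $P_2\cup P_{p+2}$. Truncate it at the first such vertex.

Again by (S1) for $(2,p+2)$, the truncated paths avoid the connected sets $T_1$ and $T_q$. So they lie in $G'$, apart from their first vertices. A path that ends on $P_2$ meets $P_4$, by (S1) for $(1,4)$. A path that ends on $P_{p+2}$ meets $P_p$, by (S1) for $(p,q)$. Thus $(2,3,4)$ or $(p,p+1,p+2)$ gives $2b$ paths as required.

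If $T_\lambda$ or $T_\rho$ were hidden in a cell, then by (F2) each of these $2b$ truncated paths would contain one of the at most three nodes of that cell. ∎

Take $T_\lambda\cap Z$ as the set of sources and $T_\rho\cap Z$ as the set of sinks. A *strand* is a source–sink path in $G'$ with no source or sink in its interior. It is *flat* if it contains no vortex vertex. By Corollary 11, every family of internally disjoint strands has fewer than $b$ members that are not flat.

A flat strand $P$ avoids $F$ by (F1). So $K(P)=T_\lambda\cup P\cup T_\rho$ is a connected subset of $I$, and (S2) gives:
$$\text{every path in }G-A\text{ from }t_\mu\text{ to a vortex vertex meets }F\cup K(P).\tag{$*$}$$
In particular, every flat strand meets $P_\mu$, and no source is adjacent to a sink.

Write $T_\mu=\{t_\mu\}\cup E_1\cup\dots\cup E_m$. Let $\kappa_i$ be the maximum number of internally disjoint strands avoiding $E_1,\dots,E_i$. Then $\kappa_0\ge2b$ and $\kappa_m<b$. Let $i$ be least with $\kappa_i<\kappa_0$, and put
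$$E=E_i,\qquad T=\{t_\mu\}\cup E_1\cup\dots\cup E_{i-1},\qquad G''=G'-T .$$
The set $T$ is connected, and every vertex of $E$ has a neighbour in $T$.

**Claim 15.** $\kappa_i\ge b$.

*Proof.* It suffices to show that no two internally disjoint flat strands $P',P''$ of $G''$ both meet $E$. Suppose they do. Follow $P_\mu$ backwards from its vortex vertex until it first meets one of them, say $P''$. Continue along $P''$ to $E$, and through $T$ to $t_\mu$. This walk avoids $F\cup K(P')$, contrary to $(*)$. ∎

By Lemma 5, $G''-E$ has a saturated cut $Y$ of size $\kappa_i$. Let $L$ and $R$ be the sets of vertices reachable in $G''-E-Y$ from the sources and from the sinks, respectively. They are disjoint and saturated.

Since $|Y|<\kappa_0$, the graph $G''-Y$ has a strand, and this strand passes through $E$. So $E$ is adjacent to both $L$ and $R$. As these sets are saturated, *every* vertex of $E$ has a neighbour in $L$ and a neighbour in $R$.

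**Claim 16.** *The class $E$ is hidden in a small cell whose three nodes lie in $L\cup\{t_\lambda\}$, in $R\cup\{t_\rho\}$, and in $T\cup F$, respectively.*

*Proof.* By Claim 15, a maximum family of internally disjoint strands in $G''-E$ contains a flat strand $P$. This strand meets $Y$ exactly once. So it consists of a segment in $L$, a vertex of $Y$, and a segment in $R$.

From each $e\in E$, follow a path through $L$ towards the sources until it first meets $K(P)$. Before that point it cannot reach $F$ or a vortex vertex: reaching $F$ first would contradict (F1), and reaching a vortex vertex first would contradict $(*)$. The path ends in $T_\lambda\cup(P\cap L)$.

Let $L_0$ be the union of $T_\lambda$, $P\cap L$, and these paths without their first vertices. Then $L_0\subseteq L\cup\{t_\lambda\}$ is a connected subset of $I$, and it is adjacent to every vertex of $E$. Define $R_0$ symmetrically.

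Let $e,e'\in E$ be distinct; such vertices exist because $E\subseteq Z$. The sets $L_0,R_0,T$ and $F,\{e\},\{e'\}$ form a $K_{3,3}$-model. By (S3), some cell $c$ hides two of them. Since $F,L_0,R_0$ contain nodes, one of $e,e'$ is hidden in $c$.

The disjoint connected sets $L_0$, $R_0$, and $T\cup F$ therefore meet $G_c$, and they contain its three nodes. If $T$ is hidden in $c$, then both $e$ and $e'$ lie in $G_c$, and neither is a node. So in every case both are hidden in $c$. Keeping $e$ and varying $e'$ proves the claim. ∎

*Proof of Theorem 3.* Let $c$ be the cell from Claim 16. The spoke $P_\mu$ passes through $E$, avoids $T\cup F$ from then on, and ends at a vortex vertex. So it subsequently meets a node $x$ of $c$ in $L$ or in $R$, say in $L$. Then $x\in T_\mu\cap Z$, and $x$ is not fixed.

The connected set $T_\lambda$ contains a node, but no node of $c$. Hence no source lies in $G_c$. Every strand in $G''-Y$ runs inside $L$ until it reaches $E$, and so it enters $G_c$ through $x$. Thus $\{x\}$ is a minimum cut of $G''-Y$. By Lemma 5, the class of $x$ is contained in a cut of size one. So $x$ is fixed, a contradiction. ∎

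## 4 Identification in Counting Logic

In this section, we deduce Theorem 1. Let $s=\max(3r,\sigma)$ and $k=2s+3$. Fix a $K_h$-minor-free graph $G$ and an arbitrary graph $H$.

### 4.1 Assembling Isomorphisms

**Definition 17.** Let $|X|\le k-2$ and let $C\subseteq V(G)$ be a union of $\chi_X$-classes. The pair $(X,C)$ is *solved* if, for every position with domain $X$, there is a $\chi_X$-preserving isomorphism from $G[C]$ onto the subgraph of $H$ induced by the same colours.

The following rules describe how pebbles may be placed and lifted. They are proved in Appendix B.

**Lemma 18.**

1. *If $(X,C)$ is solved and $C'\subseteq C$ is a union of $\chi_X$-classes, then $(X,C')$ is solved.*
2. *Let $C$ be a union of $\chi_X$-classes, let $X\subseteq X^+$ with $|X^+|\le k-3$, and let $D\subseteq\operatorname{fix}(X^+)$. For $v\in C\setminus D$, let $C_v$ be the component of $G[C\setminus D]$ containing $v$. If every $(X^+\cup\{v\},C_v)$ is solved, then so is $(X,C)$.*
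3. *Let $X\subseteq X^+$ with $|X^+|\le k-2$. If $(X,C)$ is solved, $N(C)\subseteq\operatorname{fix}(X)$, and $X^+\cap C\subseteq X$, then $(X^+,C)$ is solved.*

### 4.2 Searching with Free Cops

**Proposition 19.** *Let $C$ be connected, $N(C)\subseteq S$, $S\cap C\ne\emptyset$, and $|S|\le s$. Then $(S,C)$ is solved.*

*Proof.* By lifting, $C$ is a union of $\chi_S$-classes. We use induction on $|C\setminus S|$, which we call the outer induction. The case $C\subseteq S$ is trivial. If $|S|<s$, add a vertex of $C\setminus S$ to $S$, and use induction and Fact 6. So assume $|S|=s$.

*Case 1: $S$ is not well-linked.* There are $S_1,S_2\subseteq S$ of equal size and a set $Y$ with $|Y|<|S_1|$ that separates them. We apply Rule 2 with $X^+=D=S\cup Y$.

The component of $G-Y$ containing $C_v$ misses $S_1$ or $S_2$. Hence $|N(C_v)|\le|Y|+s-|S_1|<s$. By induction, $(N(C_v)\cup\{v\},C_v)$ is solved. By Rule 3, so is $(X^+\cup\{v\},C_v)$.

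*Case 2: $S$ is well-linked.* Take $X$ from Theorem 3 and put $D_0=\operatorname{fix}(X)$. We prove the following statement.

> Let $C'\subseteq C\setminus D_0$ be connected, and let $U\subseteq V(G)\setminus D_0$ satisfy $N(C')\subseteq D_0\cup U$, $U\cap C'\neq\emptyset$, and $|U|\le r$. Then $(X\cup U,C')$ is solved.

The proposition follows from its instances $U=\{v\}$, by Rule 2 with $X^+=X$ and $D=D_0$.

We use an inner induction on $|C'\setminus U|$. As before, we may assume $|U|=r$. Below we choose a set $Y$ with $|Y|<r$ and apply Rule 2 with $X^+=X\cup U\cup Y$ and $D=U\cup Y$. Note that $|X^+|\le s+3r\le k-3$. Let $C_v$ be the component of $G[C'\setminus D]$ containing $v$.

Suppose first that $U$ is not well-linked in $G-D_0$. Choose $Y$ in that graph as in Case 1. Then $|N(C_v)\setminus D_0|<r$. The inner induction applies to $C_v$ and $(N(C_v)\setminus D_0)\cup\{v\}$, and Rule 3 shows that $(X^+\cup\{v\},C_v)$ is solved.

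Suppose now that $U$ is well-linked in $G-D_0$. By Theorem 3 and Menger's theorem, some $Y$ with $|Y|<r$ separates $U$ from $S$ in $G$. The component $K$ of $G-Y$ containing $v$ misses $U$ or $S$.

If $K$ misses $U$, then $N(C_v)\setminus D_0\subseteq Y$. We conclude by the inner induction and Rule 3, as above.

If $K$ misses $S$, let $C^+$ be the component of $G-X^+$ containing $v$. Then $C_v\subseteq C^+\subseteq C\setminus S$ and
$$N(C^+)\subseteq(X\setminus S)\cup U\cup Y .$$
So $|N(C^+)|<3r\le s$, and $(N(C^+)\cup\{v\},C^+)$ is solved by the outer induction. By Rules 3 and 1, $(X^+\cup\{v\},C_v)$ is solved. ∎

*Proof of Theorem 1.* Let $|X|<s$. Apply Rule 2 to $C=V(G)$ with $X^+=D=X$. By Proposition 19, $(X,V(G))$ is solved. So every position with domain $X$ extends to an isomorphism $G\to H$. The cases $|X|=0$ and $|X|=1$, the latter with $H=G$, give the two assertions. ∎

*Proof of Corollary 2.* The upper bound follows from Theorem 1 and Dvořák's theorem [3]. For the lower bound, the construction of Cai, Fürer, and Immerman [2] over cubic expanders gives non-isomorphic $\mathsf C^k$-equivalent graphs with $O(k)$ edges; see [4] for an uncoloured version of the construction. A graph with fewer than $\binom h2$ edges has no $K_h$-minor. ∎

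## 5 Outlook

We showed that the number of variables needed to identify all $K_h$-minor-free graphs is $h^{\Theta(1)}$. The main remaining problem is the exponent. Ours is large, since it is inherited from Theorem 8, while the lower bound is only quadratic. Do $h^{2+o(1)}$ variables suffice? A positive answer would probably require a proof of Theorem 3 that avoids the structure theorem.

Grohe's work also shows that fixed-point logic with counting captures polynomial time on every class with an excluded minor. Our argument makes non-canonical choices and does not yield this statement. It would be interesting to know whether Theorem 3 leads to a short proof of it as well.

## A Material Omitted in Sections 2 and 3

### A.1 Lifting Paths and Averaging Cuts (Proof of Lemma 5)

For the first item, take any vertex of the union. Lift a path from its class to the singleton class, starting at that vertex.

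For the second, direct the edges between consecutive classes forwards. After any one vertex is deleted, another vertex of its class still lies on a lift. By Menger's theorem, there are two disjoint directed paths from the first class to the last.

For the third, let $Y$ be a minimum cut, and let $L$ be the set of vertices reachable from the sources once $Y$ is deleted. For a class $E$, put
$$\alpha(E)=\frac{|E\cap L|}{|E|},\qquad \gamma(E)=\frac{|E\cap(L\cup Y)|}{|E|}.$$
Let $E,E'$ be adjacent classes. Every edge from $E\cap L$ to $E'$ ends in $L\cup Y$, so biregularity gives $\alpha(E)\le\gamma(E')$.

For $\theta\in(0,1]$, let $Y_\theta$ be the union of the classes with $\alpha(E)<\theta\le\gamma(E)$. Source classes have $\alpha=1$ and sink classes have $\gamma=0$, so $Y_\theta$ avoids them. On any source–sink path, the first class with $\alpha<\theta$ lies in $Y_\theta$. Hence $Y_\theta$ is a saturated cut.

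For uniformly random $\theta$, the expected size of $Y_\theta$ is $|Y|$. So $Y_\theta$ is almost surely a minimum cut. It contains any given class that meets $Y$ with positive probability. ∎

### A.2 Many Spokes Run in Parallel (Proof of Lemma 10)

Keep at most one spoke starting in each cell, and then keep $4am$ spokes that end in the same vortex $c^*$. The last vertex of each is a node of $c^*$.

The nodes of $F$ are spanned by a tree in $\widehat G$ that uses no centres. The *trace* of a spoke is the path in $\widehat G$ that starts at a node of $F$ in the cell of its first edge and then visits its other nodes in order, through the cells that the spoke uses. Contract the tree to a point $f$, and the disc $c^*$ to a point $g$. The traces become $4am$ internally disjoint arcs from $f$ to $g$ in $\Sigma$.

Consider the faces $\Phi$ of this two-vertex multigraph. Write $\ell(\Phi)$ for the length and $e(\Phi)$ for the Euler characteristic of $\Phi$. Euler's formula gives
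$$\sum_\Phi\bigl(\ell(\Phi)/2-e(\Phi)\bigr)\le a .$$
A disc bounded by two arcs contributes zero, and every other face contributes at least $\ell(\Phi)/4$. So the other faces occupy at most $2a$ of the corners at $f$. At most $a$ further corners belong to two-sided discs that contain another vortex.

Hence there are $m$ consecutive arcs such that the faces between them are two-sided discs containing no other vortex. Let $P_1,\dots,P_m$ be the corresponding spokes. Let $\Delta_{i,j}$ be the disc between the traces of $P_i$ and $P_j$.

Represent each node by itself, and each hidden vertex by the centre of its cell. The ends of an edge in a small cell have equal or adjacent representatives. Traces use no centres, and the centre of a cell shares a face of $\widehat G$ with each edge between its nodes. So the interior vertices of $P_l$ are represented inside $\Delta_{i,j}$ if $i<l<j$, and outside if $l<i$ or $l>j$. In particular, $I$ is represented inside $\Delta_{1,m}$.

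*(S1).* Before the contraction, $\Delta_{i,j}$ meets $c^*$ in a boundary arc between the last vertices of $P_i$ and $P_j$. Let $B_{i,j}$ consist of these vertices and at most $a$ vertices that separate, in $G_{c^*}$, the nodes in the interior of this arc from the other nodes.

Consider a path that avoids $F\cup P_i\cup P_j\cup B_{i,j}$. It cannot cross the boundary of $\Delta_{i,j}$ in a small cell. It cannot change sides within $c^*$, by the choice of $B_{i,j}$. No other vortex lies in $\Delta_{i,j}$. So the path stays on one side.

*(S2).* Extend a $t_i$–$t_j$ path in $K$ by the first edges of $P_i$ and $P_j$. Its trace, taken with the same nodes of $F$ as for these spokes, is a loop at $f$ inside $\Delta_{1,m}$ that avoids $g$.

The first cells of $P_i,P_l,P_j$ are distinct and occur in this order at $f$. So either $t_l\in K$, or the representative of $t_l$ lies inside the loop. No vortex node lies inside the loop. Therefore every path from $t_l$ to a vortex vertex meets $F\cup K$.

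*(S3).* If no cell hid two branch sets, the construction of Observation 9 would give a $K_{3,3}$-model drawn in the disc $\Delta_{1,m}$, with $F$ represented by $f$. This is impossible. ∎

## B Placing and Lifting Pebbles (Proof of Lemma 18)

For Rule 1, restrict the isomorphism.

For Rule 2, extend the given position to $X^+$, and let $f$ be the bijection from Fact 6. Let $G_1=G[C\setminus D]$, and let $H_1$ be the subgraph of $H$ with the same $\chi_{X^+}$-colours. Then $f$ maps $V(G_1)$ onto $V(H_1)$.

By lifting paths to $v$ and to $f(v)$, the component $C_v$ is a union of $\chi_{X^+\cup\{v\}}$-classes, and the same colours induce the component of $f(v)$ in $H_1$. By hypothesis, these two components are isomorphic as $\chi_{X^+}$-coloured graphs.

So for each isomorphism type, $G_1$ and $H_1$ have equally many vertices in components of that type. Hence there is a colour-preserving isomorphism $G_1\to H_1$. Send each vertex of $C\cap D$ to the unique vertex of its colour. Adjacency to a fixed vertex is determined by colour, so the result is the required isomorphism.

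For Rule 3, let $\pi$ be a position with domain $X^+$, and let $\varphi$ be the isomorphism for its restriction to $X$. Extend $\varphi$ to $N(C)$ by sending each vertex to the unique vertex of its $\chi_X$-colour. By Fact 6, the two vertices also have the same $\chi_{X^+}$-colour. For every $v\in C$, the extended map sends the neighbours of $v$ bijectively to the neighbours of $\varphi(v)$.

The vertices of $X^+\setminus X$ lie outside $C$. Their images under $\pi$ lie outside $\varphi(C)$, since $\pi$ preserves $\chi_X$. So $\varphi$ preserves the initial colours for $X^+$ on $C$. By induction on the rounds of colour refinement, it preserves $\chi_{X^+}$. ∎
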